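\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}

\title{Quasi-isometric rigidity of sphere complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sphere complex of a connect sum of $n$ copies of $S^1\times S^2$, also called the free splitting complex of $F_n$, is a Gromov hyperbolic complex on which $\Out(F_n)$ acts. We prove that for $n\ge 8$ every quasi-isometry of this complex is at bounded distance from a unique element of $\Out(F_n)$. This is the analog of the theorem of Rafi and Schleimer for curve complexes. We also show that sphere complexes of distinct ranks, both at least $8$, are not quasi-isometric.
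\end{abstract}

\maketitle

\section{Introduction}

Apart from a few small surfaces, the curve complex is rigid in three senses. Its simplicial automorphisms come from homeomorphisms~\cite{Iv}. It has finite subcomplexes whose locally injective simplicial maps come from homeomorphisms~\cite{AL}. Finally, Rafi and Schleimer proved that each of its quasi-isometries is at bounded distance from a simplicial automorphism~\cite{RS}. By the last result, the mapping class group can be recovered from the large-scale geometry of the curve complex alone.

For $\Out(F_n)$ the corresponding object is Hatcher's sphere complex $\Sc(F_n)$, whose simplices are systems of essential spheres in $\#_n S^1\times S^2$~\cite{Ha}. For $n\geq 3$ it has the first two forms of rigidity, by theorems of Aramayona and Souto~\cite{AS} and of Bering and Leininger~\cite{BL}. As for its large-scale geometry, Handel and Mosher proved that it is hyperbolic~\cite{HM}, and Bestvina, Chaika, and Hensel proved that it is one-ended for $n\ge18$~\cite{BCH}. We establish the third form of rigidity, which to our knowledge was not known in any rank.

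\begin{theorem}\label{main}
Let $n,n'\ge 8$ and let $f\colon\Sc(F_n)\to\Sc(F_{n'})$ be a $K$-quasi-isometry. Then $n=n'$, and $f$ is at bounded distance from a unique element of $\Out(F_n)$. The bound depends only on $K$ and $n$.
\end{theorem}

\begin{corollary}
For $n\ge8$ the quasi-isometry group of $\Sc(F_n)$ is $\Out(F_n)$.
\end{corollary}

Rafi and Schleimer pass to a quasi-isometry of the mapping class group and apply the rigidity of that group~\cite{BKMM}. We do not pass to $\Out(F_n)$. Instead we recover free factors from the coarse geometry, one corank at a time.

In Sections~\ref{S:ends} and~\ref{S:bijection} we study detours around balls. We show that $f$ induces a bijection on nonseparating spheres, together with quasi-isometries of their links. The link of a sphere with vertex group $A$ fibers over $\Sc(A)$, and the fibers are products of two trees. In Sections~\ref{S:thin} and~\ref{S:descent} we show by a dimension argument that quasi-isometries preserve these fibers, so the construction can be repeated inside $A$. A second dimension argument, in Section~\ref{S:corank two}, shows that the resulting action on factors of corank two does not depend on $A$. In Section~\ref{S:end} we deduce that the bijection on spheres is simplicial.

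Several ideas come from earlier work. Measuring detours is the starting point of~\cite{RS}, and pushing paths outward through links is in the spirit of Schleimer~\cite{Sch} and Wright~\cite{Wr}. Our projection to a link is a version of the submanifold projections of~\cite{SS,HH}. The dimension arguments belong to the tradition of coarse separation, as in~\cite{FM,KK}. Lemma~\ref{antipode} is a relative version of the antipode lemma of Bestvina and Bridson~\cite{BB}.

\begin{remark}
Some restriction on the rank is needed. The complex $\Sc(F_2)$ is quasi-isometric to the Farey graph, hence to a regular tree of infinite valence, so its quasi-isometry group is uncountable. We do not settle the ranks $3\le n\le7$. The bijection on spheres exists for all $n\ge4$, and the bound $n\geq 8$ comes from the spheres that we are able to find in the Gromov boundary.
\end{remark}

\section{Spheres, trees, and angles}\label{S:blocks}

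\begin{notation}
Let $F$ be a free group of rank $n\ge3$, let $G=\Out(F)$, and let $M=\#_nS^1\times S^2$. Graphs are identified with their vertex sets. The word \emph{Lipschitz} allows an additive error. When a path is pushed forward by a quasi-isometry, consecutive image points are joined by geodesics.
\end{notation}

A \emph{free splitting} of $F$ is a minimal action on a simplicial tree, not a point, with trivial edge stabilizers and no vertices of valence two. Sphere systems in $M$ correspond to free splittings, and single spheres to splittings with one orbit of edges~\cite{AS}. We use three graphs.
\begin{itemize}
\item $\Sc(F)$ is the graph of spheres, with edges for disjointness.
\item $\Tc(F)$ is the graph of free splittings, with edges for collapse maps. It is the $1$-skeleton of the barycentric subdivision of the sphere complex.
\item $\Nc=\Nc(F)$ is the graph of nonseparating spheres. Two are adjacent if they are disjoint and their union does not separate $M$.
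\end{itemize}
A separating sphere, or a separating pair of nonseparating spheres, has a nonseparating sphere on each side. Thus these graphs are equivariantly quasi-isometric, and we move between them freely. They are hyperbolic~\cite{HM}.

A vertex $v$ of $\Nc$ is a splitting $F=A_v*\langle t\rangle$, and it is determined by the conjugacy class of the corank one factor $A_v$. The group $G$ is transitive on oriented edges of $\Nc$. We write $\Gamma_v$ for the stabilizer of $v$, and $H_{v,w}=\Gamma_v\cap\Gamma_w$.

Free factors are malnormal, so the graphs attached to a free factor $A$ depend only on its conjugacy class. If $A$ is not elliptic in $T$, its minimal subtree is a free splitting $T|A$ of $A$. This restriction takes collapses to collapses wherever it is defined. An element \emph{fills} $A$ if it lies in no proper free factor of $A$. If such an element is elliptic in a free splitting, then so is $A$.

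We need three known results.

\begin{theorem}[{\cite[Section 3]{HW}}]\label{HW}
The natural map $\Out(F)\to\Aut(\Nc(F))$ is an isomorphism.
\end{theorem}

\begin{lemma}[Whitehead, see~\cite{St}]\label{whitehead}
Consider finitely many nontrivial elements of a free group. If they are all elliptic in some free splitting, then in every basis their Whitehead graph is disconnected or has a cut vertex. Otherwise, in some basis it is connected and has no cut vertex.
\end{lemma}

\begin{theorem}\label{arcs}
Let $S$ be a compact planar surface with $n+1$ boundary components and $\pi_1S=F$. Sending an arc to its dual splitting embeds the arc graph quasi-isometrically in $\Sc(F)$~\cite{BI}. If $n\ge4$, the boundary of the arc graph contains the space of ending laminations as a $\Mod(S)$-invariant subspace~\cite{Ph}, and this space is homeomorphic to the N\"obeling space of dimension $n-3$~\cite{Ga}.
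\end{theorem}

Fix such a surface $S$ and write $\Lambda\subset\partial\Nc$ for this subspace. It is path connected. By the Menger--N\"obeling embedding theorem~\cite[Chapter V]{HuW} it contains an embedded sphere $S^{n-3}$. If $n\ge7$, it also contains an embedded cylinder $S^3\times[0,1]$ whose ends lie in any two prescribed nonempty open subsets.

For a nonseparating arc $w$ of $S$, put $G_w=\Gamma_w\cap\Mod(S)$. Cutting along $w$ gives a planar surface $S_w$ with $n$ boundary components and fundamental group $A_w$. The $G_w$-orbits in $\Tc(A_w)$ are quasi-isometric to the arc graph of $S_w$. In particular they are unbounded when $n\ge4$.

\begin{definition}
Let $A$ be free of rank at least $3$. The graph $\Ec(A)$ has as vertices the pairs $(T,p)$, where $T\in\Tc(A)$ and $p$ is a vertex of $T$. Its edges move $p$ across an edge of $T$, or collapse $T$ and carry $p$ along. The graph $\Lc(A)$ is defined in the same way from triples $(T,p,q)$, moving one point at a time. The \emph{coordinates} of $(T,p,q)$ are $(T,p)$ and $(T,q)$. We write $\beta\colon\Lc(A)\to\Tc(A)$ for the projection.
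\end{definition}

The group $\Aut(A)$ acts on $\Ec(A)$, with the inner automorphism $a\in A$ acting by $(T,p)\mapsto(T,ap)$. The group $\Gamma(A)$ of pairs of automorphisms in the same outer class acts coboundedly on $\Lc(A)$. It contains two commuting normal copies $A_1,A_2$ of $A$, which move $p$ and $q$ respectively.

Three distinct points of $\partial A$ have a median $s(T)$ in every $T\in\Tc(A)$, and collapses preserve medians. We call such a function $s$ a \emph{section}. The map $T\mapsto(T,s(T))$ takes paths to paths, and every vertex of $\Ec(A)$ lies on a section.

If $C$ is a free factor that is not elliptic in $T$, then $(T,p)$ restricts to a vertex of $\Ec(C)$: project $p$ to $T|C$ and take a nearest vertex. This takes adjacent pairs to pairs at bounded distance.

\begin{lemma}\label{pointed}
Let $A$ be free of rank $m\geq3$.
\begin{enumerate}
\item If $p''\in[p,p']\subset T$, then $d((T,p),(T,p''))\le d((T,p),(T,p'))$.
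\item If the coordinates of two vertices of $\Lc(A)$ are at distances $d_1$ and $d_2$, then the vertices are at distance at most $d_1+2d_2$.
\item If $c$ fills $A$ and $x\in\Ec(A)$, then $d(x,c^kx)\to\infty$.
\item Any two vertices of $\Lc(A)$ outside $B(x,3r)$ are joined by a path outside $B(x,r)$.
\item Suppose $y,y'\in\Lc(A)$ lie in the fiber of $x$, and each of their coordinates is at distance more than $2r$ from the corresponding coordinate of $x$. Then they are joined outside $B(x,r)$ by a path of length at most $3d(y,y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $s,s''$ be sections through $(T,p)$ and $(T,p'')$. In each tree $T'$, project to the segment $[s(T'),s''(T')]$. This map of $\Ec(A)$ does not increase distances, fixes $(T,p)$, and sends $(T,p')$ to $(T,p'')$.

(2) Move the first coordinate along a geodesic while the second follows a section. The second coordinate is then within $2d_2$ of its target. Move it there along a geodesic while the first follows a section.

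(3) We use a counting quasimorphism, as in~\cite{BM}. By Lemma~\ref{whitehead}, after conjugating $c$ we may choose a basis in which it is cyclically reduced and its Whitehead graph is connected without cut vertex. Let $\chi$ be the homogenized Brooks quasimorphism counting the word $c^2$. Then $\chi(c)>0$, and by Lemma~\ref{whitehead} $\chi$ vanishes on proper free factors.

An element that moves a vertex of a free splitting by at most $k$ is a product of at most $2k+1$ vertex group elements and stable letters, so $|\chi|=O(k+1)$ on it. Fix a section $s$. For each $(T,p)$ choose $a\in A$ with $d_T(p,as(T))\le3m$. Then $(T,p)\mapsto\chi(a)$ is coarsely well defined and Lipschitz, and it tends to infinity along $c^kx$.

(4) Write $x=(T_0,p_0,q_0)$. If a section is at distance more than $2r$ from $(T_0,p_0)$ over $T_0$, then it misses the $r$-ball about $(T_0,p_0)$. By (3) there are such sections $s_1$ for $p_0$ and $s_2$ for $q_0$. By (2), a vertex $(T,p,q)$ outside $B(x,3r)$ has a coordinate, say the first, at distance more than $r$ from that of $x$. Slide $q$ to $s_2(T)$, then slide $p$ to $s_1(T)$, and then follow both sections to $T_0$.

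(5) Use the path from (2). At every moment one coordinate lies on a section that misses the relevant $r$-ball.
\end{proof}

\begin{definition}
For $v\in\Nc$, the \emph{angle} $\angle_v(x,y)$ is the distance from $x$ to $y$ in the graph $\Nc-v$. The \emph{link} $L_v$ is the graph whose vertices are the neighbors of $v$ in $\Nc$, with edges for disjointness.
\end{definition}

Write $F=A*\langle t\rangle$ with $A=A_v$, and assume $n\geq4$. A triple $(T,p,q)$ determines a refinement of $v$: attach to $T$ an edge with stable letter $t$, with its ends at $p$ and $q$. This identifies $L_v$ with the set of triples for which $T$ is a nonseparating sphere of $A$. The group $\Gamma_v$ permutes these refinements. It therefore acts on $\Lc(A)$, permuting the fibers and preserving or exchanging the two coordinates.

\begin{lemma}\label{link}
The graph $\Nc-v$ is connected. There is a Lipschitz map $\pi_v\colon\Nc-v\to\Lc(A)$ with $\beta\pi_v(x)=x|A$ that extends the inclusion of $L_v$. The graph $L_v$ is quasi-isometric to $\Lc(A)$, and its path metric is comparable to $\angle_v$.
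\end{lemma}

\begin{proof}
The factor $A$ is not elliptic in any $x\ne v$. Let $\pi_v(x)$ be the tree $x|A$, marked by vertices nearest to the projections of $t^{\pm\infty}\in\partial F$. Passing to a common refinement of adjacent spheres shows that $\pi_v$ is Lipschitz.

Every vertex of $\Lc(A)$ is near $L_v$. A path in $\Lc(A)$ between vertices of $L_v$ gives a path of comparable length of spheres in $M-v$ in which $A$ is not elliptic. (To move a marked point across an edge, attach the new edge at the midpoint.) If one of these spheres separates $M-v$, then both sides have positive genus. We can then delete it, or replace it by a nonseparating sphere on the side away from its two neighbors. This yields a path in $L_v$ of comparable length.

Finally, adjacent vertices of $L_v$ are at distance at most $2$ in $\Nc-v$. The lemma follows.
\end{proof}

The group $\Gamma_v$ acts on $L_v$ with one orbit of vertices and finitely many orbits of edges. Fix $w\in L_v$. We always give $\Gamma_v$ the word metric of a symmetric generating set $\Sigma_v$ consisting of $H_{v,w}$ and finitely many other elements. Then $g\mapsto gw$ is a quasi-isometry $\Gamma_v\to\Lc(A_v)$. For any fixed $x\ne v$, the quantity $\angle_v(gx,g'x)$ is comparable to $d(g,g')$ up to an additive error.

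\section{Paths around a ball}\label{S:ends}

In this section $n\ge4$. A \emph{ray} is an edge path in $\Nc$ that is a quasi-geodesic with fixed constants, chosen so that every vertex is joined by a ray to every boundary point. Fix an oriented edge $(v_0,w_0)$ and rays $\varrho_1,\varrho_2$ from $v_0$ to distinct points of $\Lambda$. By hyperbolicity there is a constant $c_0$ such that, for all $g\in G$ and $o\in\Nc$,
\begin{equation}\label{away}
d(o,g\varrho_i)\ge d(o,gv_0)-c_0\quad\text{for $i=1$ or $i=2$.}
\end{equation}

Call two boundary points \emph{$(o,r)$-equivalent} if rays converging to them have tails in the same component of $\Nc-B(o,r)$. The equivalence classes are open, so each translate of $\Lambda$ lies in one class.

\begin{proposition}\label{ends}
Let $o\in\Nc$ and $r\ge0$.
\begin{enumerate}
\item[(a)] All points of $G\Lambda$ are $(o,r)$-equivalent. By~\eqref{away}, the corresponding component $\Nc_r(o)$ of $\Nc-B(o,r)$ contains every vertex at distance more than $r+c_0$ from $o$.
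\item[(b)] If $w$ is adjacent to $o$ and $x\in\Nc_r(o)$, then $H_{o,w}\,x$ is bounded in the path metric of $\Nc_r(o)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We induct on $r$, treating all $o$ at once. For $r=0$, the graph $\Nc-o$ is connected and $H_{o,w}$ fixes its vertex $w$.

Assume both statements for $r$. Let $w\ne o$ be a nonseparating arc of $S$. Choose a ray in $\Nc_r(w)$ from a vertex $x$ to a point $\xi\in\Lambda$. By induction, $x$ is joined to each $sx$, for $s\in\Sigma_w$, by a path in $\Nc_r(w)$ of uniformly bounded length. Let $P$ be the union of these paths and the ray.

Suppose $g\in\Gamma_w$, $y\in P$, and $gy\in B(o,r+1)$. Since $d(w,gy)>r$, a geodesic from $o$ to $gy$ misses $w$, and so $\angle_w(o,gy)\le r+1$. Also $y$ lies on one of the short paths or on a bounded initial part of the ray, so $\angle_w(x,y)$ is bounded. Hence $g$ lies in a bounded subset $Z$ of $\Gamma_w$. We conclude:
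\begin{itemize}
\item[($*$)] A path of length $k$ in $\Gamma_w-Z$ from $g$ to $g'$ gives a path of length $O(k)$ from $gx$ to $g'x$ outside $B(o,r+1)$. The translates of the ray by $g$ and $g'$ also miss this ball.
\end{itemize}

(a) Let $\gamma\in\Gamma_w$. As $G_w$ is unbounded in $\Gamma_w$, Lemma~\ref{pointed}(4) provides $g\in G_w$ such that $g$ and $\gamma g$ are joined in $\Gamma_w-Z$. By ($*$), the sets $\Lambda$ and $\gamma\Lambda$ are $(o,r+1)$-equivalent. Translating, $g\Lambda$ and $g\gamma\Lambda$ are $(o,r+1)$-equivalent for any $g\in G$ with $gw\ne o$.

Now take $n$ arcs cutting $S$ into a disk. The group $G$ is generated by the transvections and inversions of the dual basis. Each such generator $\gamma$ fixes at least $n-1\geq 2$ of the corresponding spheres. For any $g$ we can therefore choose $w$ fixed by $\gamma$ with $gw\ne o$. This proves (a) for $r+1$.

(b) By transitivity we may assume that the neighbor $w$ of $o$ is an arc of $S$. By Lemma~\ref{pointed}(3) we can choose $g\in\Gamma_w$ so that $go\in\Lc(A_w)$ lies in the fiber of $o$, with both coordinates as far as we like from those of $o$. For $h\in H_{o,w}$ the vertex $hgo$ has the same property, and $d(go,hgo)\le2d(o,go)$ in $\Lc(A_w)$. By Lemma~\ref{pointed}(5), the elements $g$ and $hg$ are joined in $\Gamma_w-Z$ by a path of length bounded independently of $h$. By ($*$), the vertex $gx$ lies in $\Nc_{r+1}(o)$ and has bounded $H_{o,w}$-orbit there. The same then holds for every vertex of this component.
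\end{proof}

It follows that large angles are the only obstruction to a short detour.

\begin{proposition}\label{detour}
For all $r$ and $D$ there is $N$ with the following property. Suppose that $x,y\notin B(o,r+c_0)$, that $d(x,y)\le D$, and that $\angle_u(x,y)\le D$ for all $u\in B(o,r+c_0)$. Then $x$ and $y$ are joined outside $B(o,r)$ by a path of length at most $N$.
\end{proposition}

\begin{proof}
On a geodesic from $x$ to $y$, consider a subpath $u_0,\dots,u_k$ whose interior vertices lie in $B(o,r+c_0)$ and whose endpoints do not. It suffices to replace each such subpath. We have $\angle_{u_i}(u_{i-1},u_{i+1})\le2D$ for $0<i<k$.

Let $\Sigma$ be the union of $H_{v_0,w_0}$ and a finite generating set of $G$. By Lemma~\ref{link} there are $g_0,\dots,g_\ell\in G$ with
\[
g_0v_0=u_0,\qquad g_\ell v_0=u_k,\qquad g_i^{-1}g_{i+1}\in\Sigma,
\]
and with $\ell$ bounded in terms of $D$. Hence there is $\rho=\rho(r,D)$ such that $B(o,r)\subset B(g_iv_0,\rho)$ for all $i$.

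Fix vertices $x_1\in\varrho_1$ and $x_2\in\varrho_2$ so far out that they and their $\Sigma$-translates lie in $\Nc_\rho(v_0)$. By Proposition~\ref{ends}, the vertex $x_1$ is joined in $\Nc_\rho(v_0)$ to $x_2$, and to each $sx_1$ with $s\in\Sigma$, by paths of bounded length. The translates of these paths by the $g_i$ miss $B(o,r)$. They connect each of $g_0x_1,g_0x_2$ to each of $g_\ell x_1,g_\ell x_2$. By~\eqref{away}, the vertex $u_0$ is joined outside $B(o,r)$ to $g_0x_1$ or $g_0x_2$ along a ray, and likewise for $u_k$.
\end{proof}

\section{The bijection on nonseparating spheres}\label{S:bijection}

Let $F'$ be a second free group, and write $\Nc'=\Nc(F')$.

\begin{proposition}\label{bijection}
Suppose $F$ and $F'$ have rank at least $4$, and let $f\colon\Nc\to\Nc'$ be a $K$-quasi-isometry. There is a bijection $v\mapsto v^f$ from $\Nc$ to $\Nc'$, with $d(f(v),v^f)$ bounded in terms of $K$ and the ranks, such that the following hold.
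\begin{enumerate}
\item For $x$ sufficiently far from $v$, the map $g\mapsto\pi_{v^f}(f(gx))$ is a quasi-isometry $\Gamma_v\to\Lc(A_{v^f})$. Up to bounded distance it is independent of $x$, and we regard it as a quasi-isometry $f^v\colon\Lc(A_v)\to\Lc(A_{v^f})$.
\item If $u\ne v^f$ and $x$ is sufficiently far from $v$, then $f(\Gamma_vx)$ is a bounded subset of the graph $\Nc'-u$.
\end{enumerate}
The bijection, and the maps $f^v$ up to bounded distance, do not change when $f$ is moved a bounded distance. A quasi-inverse of $f$ induces their inverses.
\end{proposition}

\begin{proof}
Let $\bar f$ be a quasi-inverse. Choose $r_1$, depending only on $K$, so that whenever $f(y)$ and $y'$ are joined by a path of length $k$ outside $B(f(v),r_1)$, we have $\angle_v(y,\bar f(y'))=O(k+1)$. Put $U_0=B(f(v),r_1+c_0)$, and let $U\supset U_0$ be any ball about $f(v)$.

Put $\psi(g)=f(gx)$ for $g\in\Gamma_v$. For $x$ far enough from $v$, Proposition~\ref{ends} shows that $\psi$ is a Lipschitz map to $\Nc'-U$. The image of $\psi$ has finite diameter $R$ in $\Nc'$. By Proposition~\ref{detour} and the choice of $r_1$:
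\begin{itemize}
\item[($*$)] A common bound on $\angle_u(\psi(g),\psi(g'))$, for all $u\in U_0$, gives a bound on $d(g,g')$.
\end{itemize}

\emph{Exactly one angle is unbounded.} Let $y=\psi(1)$ and $a_u(g)=\angle_u(y,\psi(g))$ for $u\in U$. These functions are uniformly Lipschitz on $\Gamma_v$. By ($*$) they have no common bound. Let $j$ be the largest integer such that the functions $a_u$ with $d(y,u)=j$ have no common bound. Let $D$ be a common bound for those with $d(y,u)>j$.

For $u\in U$ with $d(y,u)=j$, put $\Omega_u=\{g: a_u(g)>R\}$. If $g\in\Omega_u$, then a geodesic from $y$ to $\psi(g)$ passes through $u$. Consider $u'\in U-\{u\}$. If $u'$ is not on the part of this geodesic after $u$, then $\angle_{u'}(u,\psi(g))\le R$. If it is, then $d(y,u')>j$, and so $\angle_{u'}(u,\psi(g))\le R+D$. Thus all angles other than the one at $u$ are uniformly bounded on $\psi(\Omega_u)$.

The frontier of $\Omega_u$ is the set of its elements that are adjacent to its complement. On the frontier $a_u$ is bounded too. By ($*$) the frontier has diameter bounded independently of $u$. By Lemma~\ref{pointed}(4) there is $D'$, independent of $u$, such that the complement of the $D'$-neighborhood of the frontier is either contained in $\Omega_u$ or disjoint from it. On that neighborhood $a_u$ is bounded independently of $u$. Choose $u$ for which $a_u$ exceeds both this bound and $R$ somewhere. Then $\Gamma_v-\Omega_u$ is bounded.

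Consequently the functions $a_{u'}$, for $u'\in U-\{u\}$, have a common bound on all of $\Gamma_v$. By ($*$), we have $u\in U_0$. If $x$ is replaced by another far vertex $x'$, then by Proposition~\ref{ends} the points $f(gx)$ and $f(gx')$ are joined outside $U_0$ by paths of length bounded independently of $g$. The same is true if $f$ is moved a bounded distance. So $u$ does not depend on these choices, and we set $v^f=u$. We have proved (2), and we have a Lipschitz map $f^v$.

\emph{The inverse.} Apply the construction to $\bar f$ at $u=v^f$, using a far vertex $y'$. For $g\in\Gamma_v$, a geodesic from $\psi(g)$ to $u$ ends with a vertex of $L_u$. Hence there is $\gamma_g\in\Gamma_u$ with $\angle_u(\psi(g),\gamma_gy')$ bounded independently of $g$.

For $u'\in U_0-\{u\}$, the angle $\angle_{u'}(\psi(g),u)$ is uniformly bounded by the above. So is $\angle_{u'}(u,\gamma_gy')$, because the angles along a fixed geodesic from $u$ to $y'$ are finite in number. By Proposition~\ref{detour}, the vertices $\psi(g)$ and $\gamma_gy'$ are joined outside $B(f(v),r_1)$ by paths of bounded length. Therefore $\angle_v(gx,\bar f(\gamma_gy'))$ is bounded.

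It follows that $\bar f(\Gamma_uy')$ is unbounded in $\Nc-v$, so $u^{\bar f}=v$. It also follows that $\bar f^u\circ f^v$ is at bounded distance from the identity. Exchanging $f$ and $\bar f$ completes the proof.
\end{proof}

\section{Thin walls}\label{S:thin}

All chains have coefficients in $\mathbb Z/2$, and the support of a chain is its set of vertices. The Rips complex $P_r(X)$ of a pseudometric space $X$ has a simplex for each finite subset of diameter at most $r$.

\begin{definition}
The space $X$ is \emph{$d$-thin} if for every $r$ there is $R$ such that each $d$-cycle $\zeta$ in $P_r(X)$ bounds in $P_R(\supp\zeta)$.
\end{definition}

Vertex maps at bounded distance from each other induce chain homotopic maps into a larger Rips complex. Hence thinness pulls back under quasi-isometric embeddings, with control of the constants. In particular it passes to bounded neighborhoods.

Suppose the vertex set of a simplicial complex $Y$ carries a pseudometric in which edges have bounded length. Call $Y$ \emph{uniformly acyclic} if every reduced cycle $\zeta$ bounds a chain whose support lies near $\supp\zeta$, within a distance depending only on the diameter of $\supp\zeta$. In that case, induction on skeleta gives a chain map from $P_r(Y)$ to $Y$ that fixes vertices and moves each simplex a bounded distance. So each cycle of $P_r(Y)$ is homologous, near its support and at a bounded scale, to a simplicial cycle of $Y$. An acyclic complex of dimension at most $d$ has no nonzero $d$-cycles. Therefore
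\begin{equation}\label{criterion}
\text{a uniformly acyclic complex of dimension at most $d$ is $d$-thin.}
\end{equation}

The next lemma says that a thin set cannot separate the two ends of an essential cylinder.

\begin{lemma}\label{crossing}
Let $Y$ be a $d$-thin subset of a connected graph $X$. For every $r\geq1$ there is $R$ with the following property. Let $V\subset X$ be finite, and let $\zeta,\zeta'$ be homologous $d$-cycles in $P_r(V)$. Suppose that $d(\supp\zeta,Y)>r$ and that $\zeta$ does not bound in $P_R(V)$. Then $\supp\zeta$ is joined to $\supp\zeta'$ by a path in $X-Y$ of length at most $r|V|$.
\end{lemma}

\begin{proof}
Write $\zeta+\zeta'=\partial\omega$. Let $\Omega$ be the set of points of $V$ that can be reached from $\supp\zeta$ by steps of length at most $r$, through points of $V$ at distance more than $r$ from $Y$. It suffices to show that $\Omega$ meets $\supp\zeta'$.

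Suppose not, and let $\omega_0$ be the sum of the simplices of $\omega$ that meet $\Omega$. A $d$-simplex meeting $\Omega$ has the same coefficient in $\partial\omega_0$ as in $\zeta$. So the cycle $\zeta+\partial\omega_0$ consists of simplices that miss $\Omega$ but are faces of simplices meeting $\Omega$. Its vertices are then within $r$ of $Y$. By thinness this cycle bounds in $P_R(V)$ for suitable $R$, and hence so does $\zeta$. This is a contradiction.
\end{proof}

Essential cycles come from the boundary.

\begin{lemma}\label{cycles}
Let $X$ be a hyperbolic graph and $Q\subset\partial X$ an embedded compact polyhedron. Fix a base point, and let $x_t(\eta)$ be the vertex at time $t$ on a ray from it to $\eta\in Q$. There is $r_0$, depending only on $X$, with the following property. Given $R\geq r_0$, let $t$ be large enough, triangulate $Q$ finely enough, and put $V=x_t(Q^{(0)})$. Then $x_t$ is a simplicial map $Q\to P_{r_0}(V)$, and $Q\to P_R(V)$ is injective on homology. In particular, if $\partial X$ contains $S^d$ with $d\geq1$, then $X$ is not $d$-thin.
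\end{lemma}

\begin{proof}
For fixed $t$, sufficiently close points of $Q$ have uniformly close images. Conversely, if $t$ is large then points whose images are within $R$ are close in $Q$. Choose a preimage of each point of $V$. Since $Q$ is a Euclidean neighborhood retract, this choice extends to a map $P_R(V)\to Q$ whose composition with $x_t$ is close to the identity, and so homotopic to it.
\end{proof}

\begin{definition}
For a free factor $C$ of corank at least two, possibly trivial, the \emph{wall} $Y_C$ is the subcomplex of the sphere complex spanned by the nonseparating spheres in which $C$ is elliptic.
\end{definition}

\begin{lemma}\label{walls}
The wall $Y_C$ is quasiconvex. Let $A$ be a free factor of rank at least $3$, possibly $F$ itself, that is not elliptic in any vertex of $Y_C$. Then $Y_C$ is uniformly acyclic for the pseudometric $d(x|A,y|A)$. If $C$ has corank two, then the subsets $Y_C\subset\Nc$ and $Y_C|A\subset\Tc(A)$ are $3$-thin.
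\end{lemma}

\begin{proof}
We describe Hatcher's surgery~\cite{Ha} in terms of partitions of $\partial F$; compare~\cite{GP}. Each side of an edge of a free splitting determines a clopen subset of $\partial F$, called a \emph{half-space}. Two half-spaces \emph{cross} if they cut $\partial F$ into four nonempty pieces. Two spheres are disjoint exactly when none of their half-spaces cross, and only finitely many half-spaces of a sphere cross a given one.

Let $W$ be a half-space of a sphere $y$. Let $U$ be a half-space of a sphere $x$ that is minimal, under inclusion, among those crossing $W$. This pair corresponds to an innermost disk of $y$. Surgery along the disk gives spheres $x',x''$ with half-spaces $U\cap W$ and $U-W$. They are disjoint from $x$ and from each other, and each has smaller intersection number with $y$ than $x$ has. We record three further properties.
\begin{itemize}
\item They are disjoint from any sphere that is disjoint from $x$ and has no half-space $V\subsetneq U$ crossing $W$. Indeed, each half-space $V\subsetneq U$ of such a sphere lies in $W$ or in its complement.
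\item If $x$ is nonseparating then so is one of $x',x''$, by homology.
\item If $C$ is elliptic in $x$ and $y$, then no translate of $U$ or $W$ divides $\partial C$. So $C$ is elliptic in $x'$ and $x''$.
\end{itemize}
Hilion and Horbez proved that surgery paths are uniform unparametrized quasi-geodesics~\cite{HiH}. Every sphere in which $C$ is elliptic is within distance one of $Y_C$ in $\Sc(F)$. So the last property gives quasiconvexity.

Next we claim that
\begin{equation}\label{ball}
d_{\Sc}(x',z)\le d_{\Sc}(x,z)\quad\text{whenever $z$ is disjoint from or equal to $y$.}
\end{equation}
This is the combing argument of~\cite{HiH}. Take a geodesic $x=x_0,\dots,x_k=z$. As long as some $x_i$ has a half-space $V\subsetneq U$ crossing $W$, choose such a $V$ minimal over all $i$, and replace that sphere by a surgery along $V$. The sequence remains a path from $x$ to $z$. The process terminates because intersection numbers with $y$ decrease. At the end $x'$ is disjoint from $x_1$, which proves~\eqref{ball}.

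Now let $\zeta$ be a cycle in $Y_C$ and let $y$ be one of its vertices. Choose a half-space $W$ of $y$. Among all half-spaces of all vertices of $\zeta$ that cross $W$, choose a minimal one $U$, belonging to $x$. Replace $x$ by a nonseparating surgery $x'$. By the three properties, this is a simplicial homotopy in $Y_C$. After finitely many steps all vertices are disjoint from $y$, and we cone off to $y$.

It remains to bound the size of this homotopy. Fix a sphere $y_1$ of the system $y|A$. We show that if all spheres of $x|A$ are within $k\ge2$ of $y_1$ in $\Sc(A)$, then so are all spheres of $x'|A$. Such a sphere has a half-space $\bar U\cap\bar W$, where $\bar U=gU\cap\partial A$ and $\bar W=gW\cap\partial A$ for some $g\in F$. If $\bar U$ crosses $\bar W$, the sphere is a surgery of a sphere of $x|A$ toward a sphere of $y|A$, and~\eqref{ball} applies in $A$. Otherwise $\bar U\cap\bar W$ equals $\bar U$ or $\bar W$, or else $\partial A-\bar W$ is a nonempty subset of $\bar U$. In the last case $\partial A-\bar W$ is a half-space of both $x''|A$ and $y|A$, so our sphere is disjoint from a sphere of $y|A$. In every case it is within $k$ of $y_1$. This proves uniform acyclicity.

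Finally, let $C$ have corank two. A simplex of $Y_C$ is a graph of groups with no separating edge. If the graph has first Betti number two, then only one vertex group is nontrivial and there are at most four edges. If it has first Betti number one, then it is a circle with at most two edges. So $\dim Y_C\le3$, and~\eqref{criterion} applies.
\end{proof}

\section{From links to free factors}\label{S:descent}

The goal of this section is the following statement. The graph $\Ec(A)$ is not hyperbolic in general~\cite{Ham}, so we use dimension in place of thin triangles.

\begin{proposition}\label{descent}
Let $A$ and $A'$ be free groups of rank at least $5$. For every quasi-isometry $\phi\colon\Lc(A)\to\Lc(A')$ there is a quasi-isometry $\phi_0\colon\Tc(A)\to\Tc(A')$ such that $\beta\circ\phi$ is at bounded distance from $\phi_0\circ\beta$.
\end{proposition}

Let $T$ be a nonseparating sphere of $A'$ with vertex group $C$. There are three kinds of splittings of $A'$ in which $C$ is elliptic: $T$ itself, its refinements by one separating edge, and those separating spheres. All are within distance $2$ of $T$. Let $\Phi_T\subset\Lc(A')$ be the union of the fibers over these splittings.

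The set $\Phi_T$ lies within distance $2$ of the fiber $T\times T$. By Lemma~\ref{pointed}(1) and (2), a bounded subset of this fiber lies in a bounded product of two subtrees. So~\eqref{criterion} shows that $\Phi_T$ is $2$-thin, with constants independent of $T$.

We first show that a large twist at a vertex of the fiber can be undone quickly only near that vertex.

\begin{lemma}\label{twist}
Let $z=(T,p,q)$ and $\tau=(c,c')\in A'\times A'$, where $c$ and $c'$ fill the stabilizers of $p$ and $q$. Let $x\notin\Phi_T$. Given $k$ and $\ell$, the following holds for all large $N$. If $x'$ and $x''$ are joined to $x$ and $\tau^Nx$ respectively by paths of length at most $\ell$ outside $\Phi_T$, and $d(x',x'')\le k$, then $d(x',z)\le9k+6$.
\end{lemma}

\begin{proof}
By Lemma~\ref{pointed}(2) and symmetry, it is enough to show that the first coordinate of $x'$ is within $3k+2$ of $(T,p)$. Suppose it is not. Take $C$ to be the stabilizer of $p$, and let $\rho$ denote restriction of first coordinates to $\Ec(C)$.

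Let $(T_i,p_i)$, for $0\le i\le k$, be the first coordinates along a path from $x'$ to $x''$. Let $s$ be a section through $(T_0,p_0)$. Then $d((T_i,p_i),(T_i,s(T_i)))\le2k$. By Lemma~\ref{pointed}(1), each vertex of the segment $[p_i,s(T_i)]$ gives a point of $\Ec(A')$ within $3k$ of $(T_0,p_0)$. If $C$ is elliptic in $T_i$, its fixed vertex gives a point within $2$ of $(T,p)$. So the segment misses that vertex.

Let $i$ be the last index for which $C$ is elliptic in $T_i$, if there is one. Then $T_{i+1}$ collapses to $T_i$, and $[p_{i+1},s(T_{i+1})]$ misses the subtree $T_{i+1}|C$. Hence $p_{i+1}$ and $s(T_{i+1})$ have the same projection to this subtree. If there is no such index, we use $p_0=s(T_0)$ instead. In either case $\rho$ is Lipschitz along the rest of the path, and so
\[
d\bigl(\rho(x''),\rho(T_k,s(T_k))\bigr)=O(k+1).
\]

Since $\beta(\tau^Nx)=\beta(x)$, the trees $T_0$ and $T_k$ are joined by a path of length at most $2\ell$ along which $C$ is never elliptic. Following $s$ over this path shows that $\rho(T_k,s(T_k))$ is within $O(\ell+1)$ of $\rho(x')$. Altogether $d(\rho(x),c^N\rho(x))=O(k+\ell+1)$. For large $N$ this contradicts Lemma~\ref{pointed}(3).
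\end{proof}

\begin{proof}[Proof of Proposition~\ref{descent}]
Write $\Gamma=\Gamma(A)$. Let $K$ be a quasi-isometry constant for $\phi$, large enough that the image of every $\Gamma$-orbit is $K$-dense.

\emph{Cylinders.} The boundary of $\Tc(A)$ contains $S^2$, by Theorem~\ref{arcs}. By Lemma~\ref{cycles}, and Lemma~\ref{walls} for the trivial factor, for each $R$ there is a simplicial $2$-cycle $\zeta$ in the barycentric subdivision of the sphere complex of $A$ that does not bound in $P_R(\supp\zeta)$. A pair of sections lifts $\zeta$ to a cycle $Z$ in $P_4(\Lc(A))$.

Any two such lifts are homologous in $P_4(\beta^{-1}(\supp\zeta))$. To see this, consider a simplex $T_0\leftarrow\dots\leftarrow T_j$ of collapses. For each square of $T_j\times T_j$, the images of its corners in all the $T_i\times T_i$ span a simplex of $P_4(\Lc(A))$. The union of these simplices deformation retracts to its part over $T_0$, which is contractible. These unions form an acyclic carrier for both lifts.

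Choose $R$ large in terms of $K$, fix $\zeta$ and $Z$, and let $o$ be a vertex of $Z$. Let $D_0$ be the diameter of $\supp Z$. For $a\in A_1\times A_2$, the cycle $aZ$ is another lift of $\zeta$. Apply $\phi\circ g$, with $g\in\Gamma$, to a homology between $Z$ and $aZ$. If the image of $Z$ bounded at a small scale in the image of this homology, then projecting back would show that $\zeta$ bounds in $P_R(\supp\zeta)$. So Lemma~\ref{crossing} gives a constant $D_1$ such that, for every $T$:
\begin{itemize}
\item[($\dagger$)] If $d(\phi(go),\Phi_T)\ge D_1$, then $\phi(go)$ is joined outside $\Phi_T$ to a vertex of $\phi(gaZ)$, and to every vertex of $\phi(gZ)$, by paths whose lengths are bounded in terms of $a$.
\end{itemize}

\emph{Rows have bounded projection.} We find $D$ such that
\begin{equation}\label{rows}
d\bigl(\beta\phi(gbo),\beta\phi(go)\bigr)\le D\quad\text{for all $g\in\Gamma$ and $b\in A_1$.}
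\end{equation}
Fix $g$ and put $x=\phi(go)$. Choose a nonseparating sphere $T$ whose distance from $\beta(x)$ is between $D_1+K+3$ and $D_1+K+8$. Following sections from $x$, choose a vertex $z$ over $T$ with $d(x,z)\le D_1+K+8$. Let $\tau$ be as in Lemma~\ref{twist}. It fixes $z$ and preserves fibers.

For each $N$ choose $g_N\in\Gamma$ with $d(\phi(g_No),\tau^Nx)\le K$. Then $d(\phi(g_No),\Phi_T)\geq D_1$, and $d(go,g_No)\le D_2$ for a constant $D_2$ independent of $g$ and $N$. Put $k=K(D_2+2D_0)+K$.

Fix $a\in A_2$ for which $D_3=d(o,ao)$ is very large compared with the constants chosen so far. Let $a_N=g_Nag_N^{-1}\in A_2$. Since $a_N$ commutes with $gbg^{-1}\in A_1$,
\[
d(a_Ngbo,gbo)=d(a_Ngo,go)\le2D_2+D_3.
\]
Thus there is $D$, independent of $g$ and $b$, with the following property. If~\eqref{rows} fails, then $\phi(gbo)$ and $\phi(a_Ngbo)$ are joined by a geodesic of bounded length that stays at distance at least $D_1$ from $\Phi_T$.

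Suppose this happens. Apply ($\dagger$) to go from $x$ to $\phi(gbZ)$ and on to $\phi(gbo)$. Follow the geodesic to $\phi(a_Ngbo)$. Apply ($\dagger$) with $b^{-1}$ to continue to a vertex $x'$ of $\phi(a_NgZ)$. Similarly, go from $\tau^Nx$ to $\phi(g_No)$, and by ($\dagger$) on to a vertex $x''$ of $\phi(g_NaZ)$. Both paths miss $\Phi_T$, and their lengths are bounded independently of $N$.

Because $g_Na=a_Ng_N$, we have $d(a_Ngo,g_Nao)\le D_2$, and so $d(x',x'')\le k$. For large $N$, Lemma~\ref{twist} gives
\[
d(x'',\tau^Nx)\le10k+6+d(z,x).
\]
On the other hand, $d(x'',\tau^Nx)\ge(D_3-D_0)/K-2K$. This contradicts the choice of $D_3$ and proves~\eqref{rows}.

The same argument applies with $A_1$ and $A_2$ exchanged. So $\beta\phi$ has uniformly bounded image on each orbit $(A_1\times A_2)go$, and hence on each fiber of $\beta$. Adjacent trees have adjacent lifts, so $\beta\phi$ descends to a Lipschitz map $\phi_0$. A quasi-inverse of $\phi$ descends in the same way, to a quasi-inverse of $\phi_0$.
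\end{proof}

\section{Factors of corank two}\label{S:corank two}

Let $f\colon\Nc\to\Nc'$ be a quasi-isometry, and suppose both ranks are at least $7$. We write $\approx$ when the distance between two expressions is bounded as the group element in them varies.

By Propositions~\ref{bijection} and~\ref{descent}, each $v\in\Nc$ gives a quasi-isometry $f_v\colon\Nc(A_v)\to\Nc(A_{v^f})$. For a fixed $x$ far from $v$ and a fixed $T\in\Nc(A_v)$, it satisfies
\begin{equation}\label{level}
f(gx)|A_{v^f}\approx f_v(gT)\qquad(g\in\Gamma_v).
\end{equation}
The same propositions apply to $f_v$. They give a bijection $C\mapsto C^{f_v}$ between the conjugacy classes of corank one factors of $A_v$ and of $A_{v^f}$. They also give quasi-isometries $f_{v,C}\colon\Nc(C)\to\Nc(C^{f_v})$.

\begin{proposition}\label{corank two}
Let $C$ be a corank two factor of $F$ that is elliptic in $v,w\in\Nc$. Then $C^{f_v}$ and $C^{f_w}$ are conjugate in $F'$, and $f_{v,C}$ is at bounded distance from $f_{w,C}$.
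\end{proposition}

\begin{proof}
The wall $Y_C$ is connected. If two disjoint spheres in it are not adjacent in $\Nc$, their common refinement is a circle with vertex groups $C$ and $\mathbb Z$. Blowing up the second vertex gives a common neighbor in $Y_C$. So we may assume that $v$ and $w$ are adjacent, and then that both are arcs of $S$.

Put $H=H_{v,w}$, which maps onto $\Out(C)$, and fix $T_1\in\Nc(C)$. For $u\in\{v,w\}$, let $T_u\in\Nc(A_u)$ be the sphere with vertex group $C$. It is fixed by $H$. Put $C_1=C^{f_v}$ and $Y=Y_{C_1}$, so that $v^f\in Y$. The map $\sigma(y)=y|C_1$ is Lipschitz on the graph $\Nc'-Y$.

\emph{Step 1: connections outside $Y$.} The maps $f\circ h$, for $h\in H$, are uniform quasi-isometries that send $v$ near the quasiconvex set $Y$. Let $r$ be large enough that they carry $P_{r_0}(\Nc)$ into $P_r(\Nc')$, where $r_0$ is from Lemma~\ref{cycles}. By the Morse lemma there is $r_1$ with the following property. Suppose that a ray from $v$ passes uniformly close to a vertex $y$, and that $d(f(hy),Y)>r_1$. Then the image under $f\circ h$ of the rest of the ray stays more than $r$ from $Y$, and is joined to $f(hy)$ by a short path outside $Y$.

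Fix a ray from $v$ to a point $\xi\in\Lambda$, and a vertex $x$ on it. Take $x$ so far out that~\eqref{level} holds at $v$ and at $w$, and that $d(f(gx),u^f)>r_1$ for $u\in\{v,w\}$ and $g\in\Gamma_u$. We claim:
\begin{itemize}
\item[($*$)] For $g,g'\in G_v\cup G_w$ there is a constant $\ell(g,g')$ such that, for every $h\in H$ with $f(hgx)$ and $f(hg'x)$ both at distance more than $r_1$ from $Y$, we have $d(\sigma f(hgx),\sigma f(hg'x))\le\ell(g,g')$.
\end{itemize}
Indeed, $g\xi$ has a neighborhood in $\Lambda$ such that rays from $v$ to its points pass uniformly close to $gx$. The same holds for $g'\xi$. Embed $S^3\times[0,1]$ in $\Lambda$ with its ends in these two neighborhoods. Lemma~\ref{cycles} turns the two ends into homologous $3$-cycles in $P_{r_0}(V)$, for a finite set $V$ far from $v$, which do not bound at a large prescribed scale. The set $V$ does not depend on $h$.

The wall $Y$ is $3$-thin, so Lemma~\ref{crossing} applies to the images of these cycles under $f\circ h$. Together with the images of the rays, it gives a path outside $Y$ from $f(hgx)$ to $f(hg'x)$, of length bounded independently of $h$. This proves ($*$).

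\emph{Step 2: computing $\sigma$.} Let $u\in\{v,w\}$, and suppose that $C_1$ is elliptic in $u^f$. Let $T'$ be the sphere of $A_{u^f}$ with vertex group $C_1$. Choose $g\in G_u$ with $gT_u$ very far from $T_u$. Then $f_u(hgT_u)$ is very far from $T'$ for all $h\in H$. By~\eqref{level}, it lies within a distance independent of $g$ and $h$ from $f(hgx)|A_{u^f}$.

Restriction to $A_{u^f}$ is Lipschitz on $\Nc'-u^f$, and it takes $Y-u^f$ to within distance $2$ of $T'$. It follows that
\begin{equation}\label{sigma}
d(f(hgx),Y)>r_1\quad\text{and}\quad\sigma f(hgx)\approx f_u(hgT_u)|C_1\qquad(h\in H).
\end{equation}
The hypothesis holds for $u=v$. Fix such an element $g\in G_v$. Applying~\eqref{level} to $f_v$ at the vertex $T_v$ gives
\begin{equation}\label{sigma v}
\sigma f(hgx)\approx f_{v,C}(hT_1)\qquad(h\in H).
\end{equation}
The right-hand side is unbounded.

\emph{Step 3: $C_1$ is elliptic in $w^f$.} Suppose not, and put $A'=A_{w^f}$. Then $A'$ is not elliptic in any vertex of $Y$, and so $Y|A'$ is $3$-thin by Lemma~\ref{walls}.

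Let $g'\in G_w$, and take $h\in H$ with $f_{v,C}(hT_1)$ sufficiently far from $\sigma(w^f)$, depending on $g'$. Either $f(hg'x)$ is within $r_1$ of $Y$, or by ($*$) and~\eqref{sigma v} the point $\sigma f(hg'x)$ is far from $\sigma(w^f)$. In the second case a geodesic from $f(hg'x)$ to $w^f$ must meet $Y$, since its length is bounded independently of $g'$ and $h$.

In both cases $f(hg'x)$ is joined to $Y$ in $\Nc'-w^f$ by a path of length bounded independently of $g'$ and $h$. By~\eqref{level}, the point $f_w(hg'T_w)$ lies in a fixed neighborhood of $Y|A'$.

One element $h$ serves for any finite set of elements $g'$. So every finite subset of $G_wT_w$ embeds in a fixed $3$-thin space, with uniform quasi-isometry constants. Hence $G_wT_w$ is $3$-thin. But it is quasi-isometric to the arc graph of $S_w$, whose boundary contains $S^3$ because $n-4\ge3$. This contradicts Lemma~\ref{cycles}.

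\emph{Step 4: conclusion.} Now Step 2 applies with $u=w$. Let $T'$ and $g'\in G_w$ be as in that step. Combining ($*$), \eqref{sigma}, and~\eqref{sigma v} gives
\[
f_w(hg'T_w)|C_1\approx f_{v,C}(hT_1)\qquad(h\in H).
\]
The right-hand side is unbounded, so $f_w(Hg'T_w)$ is unbounded in $\Nc(A_{w^f})-T'$. By Proposition~\ref{bijection}(2), applied to $f_w$ at $T_w$, we have $T'=(T_w)^{f_w}$. That is, $C_1=C^{f_w}$. By~\eqref{level} for $f_w$, the left-hand side is then $\approx f_{w,C}(hT_1)$. Since $HT_1=\Nc(C)$, the proposition follows.
\end{proof}

We may therefore write $C^f$ for $C^{f_v}$. If $C$ is elliptic in $v$, then $C^f$ is elliptic in $v^f$.

\section{From coarse rigidity to simplicial rigidity}\label{S:end}

It remains to recognize adjacency in $\Nc$ from containments among free factors.

\begin{lemma}\label{antipode}
Let $u\ne w$ be vertices of $\Nc$ such that $A_u$ and $A_w$ contain a common corank two factor $C$. Let $D\ne1$ be a corank one factor of $C$. Let $C'\ne C$ be a corank one factor of $A_u$ containing $D$. Suppose that for every corank one factor $C''$ of $A_w$ containing $D$, both $C'$ and $C''$ are elliptic in some sphere. Then $u$ and $w$ are adjacent.
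\end{lemma}

\begin{proof}
Write $F=A_u*\langle s\rangle$ and $A_w=C*\langle d\rangle$. Put $d$ in normal form,
\[
d=b_0s^{\epsilon_1}a_1s^{\epsilon_2}\cdots a_{k-1}s^{\epsilon_k}b_k,
\]
where $a_i,b_0,b_k\in A_u$, $\epsilon_i=\pm1$, and $a_i\ne1$ whenever $\epsilon_{i+1}=-\epsilon_i$. Since $u\ne w$, we have $k\ge1$. If $k=1$, then $F=A_u*\langle d\rangle$, and $u$ and $w$ are adjacent. We suppose $k\ge2$ and derive a contradiction.

Choose $c$ filling $C'$. Choose $g$ filling $C$ so that it commutes with none of the nontrivial elements among $b_k^{-1}a_ib_k$ and $b_0a_ib_0^{-1}$. If $c$ and $g$ were both elliptic in a free splitting of $A_u$, then $C$ and $C'$ would fix the unique vertex fixed by $D$. Comparing ranks would give $C=C'$. So by Lemma~\ref{whitehead}, $A_u$ has a basis $\mathcal B$ in which the Whitehead graph $\mathcal W_0$ of $\{c,g\}$ is connected without cut vertex. Let $g_0$ be the cyclic reduction of $g$.

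For every $N$, the group $D*\langle g^Nd\rangle$ is a corank one factor of $A_w$. So $c$ and $g^Nd$ are both elliptic in some sphere. The element $g^Nd$ is conjugate to $s^{\epsilon_1}a_1\cdots s^{\epsilon_k}a_k$, where $a_k=b_kg^Nb_0$. We read indices modulo $k$. For $r_+,r_-\in A_u$, substitute $s=r_-\,s'\,r_+^{-1}$. The cyclic word becomes
\[
s'^{\,\epsilon_1}a_1'\cdots s'^{\,\epsilon_k}a_k',\qquad a_i'=r_{\epsilon_i}^{-1}\,a_i\,r_{-\epsilon_{i+1}}.
\]
Choose $r_\pm$ to minimize the total length of the $a_i'$ in the basis $\mathcal B$.

We claim that, for large $N$, some $a_i'$ contains $g_0^{2}$ or $g_0^{-2}$ as a subword. Otherwise any product of at most four of the $a_i'^{\,\pm1}$ contains at most three disjoint copies of these words. Form a graph with vertices $+$ and $-$, whose $i$th edge joins $\epsilon_i$ to $-\epsilon_{i+1}$. Both vertices have valence $k$.
\begin{itemize}
\item If the $k$th edge is a loop or is parallel to another edge, then a product of at most two of the $a_i'^{\,\pm1}$ is conjugate to $g^Nb$, where $b$ is independent of $N$.
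\item If not, there is a loop at each vertex, say the $i$th edge at $\epsilon_k$ and the $j$th edge at the other vertex. Then $a_i,a_j\ne1$, and $a_i'a_k'a_j'a_k'^{-1}$ is conjugate to $(b_k^{-1}a_ib_k)\,g^N(b_0a_jb_0^{-1})\,g^{-N}$.
\end{itemize}
In both cases the cyclic reduction contains $g_0^{N-O(1)}$. This proves the claim.

Thus the Whitehead graph $\mathcal W$ of $\{c,g^Nd\}$ in the basis $\mathcal B\cup\{s'\}$ contains $\mathcal W_0$. Its two other vertices are $\nu_\epsilon=s'^{-\epsilon}$, for $\epsilon=\pm$. Each has valence $k$, and the edges at $\nu_\epsilon$ record the ends of the $a_i'$ at which $r_\epsilon$ appears. By Lemma~\ref{whitehead}, deleting at most one vertex from $\mathcal W$ separates one or both of $\nu_\pm$ from what remains of $\mathcal W_0$. This leaves three possibilities.
\begin{itemize}
\item All edges at $\nu_\epsilon$ go to $\nu_{-\epsilon}$. Then every $a_i'$ is trivial, contrary to the claim.
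\item All edges at $\nu_\epsilon$ go to a single letter $e\in\mathcal B^{\pm1}$. Then replacing $r_\epsilon$ by $r_\epsilon e$ reduces the total length.
\item All edges at $\nu_+$ and $\nu_-$ join them to each other or to a single letter $e$. Then replacing both $r_\pm$ by $r_\pm e$ keeps the trivial $a_i'$ trivial and shortens the others.
\end{itemize}
Each case is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Regard $f$ as a quasi-isometry $\Nc(F)\to\Nc(F')$. We show that the bijection $v\mapsto v^f$ preserves adjacency.

Let $u$ and $w$ be adjacent. Write
\[
F=C*\langle y\rangle*\langle d\rangle,\qquad A_u=C*\langle y\rangle,\qquad A_w=C*\langle d\rangle.
\]
Choose a corank one factor $D$ of $C$, and put $C'=D*\langle y\rangle$. If $C''$ is a corank one factor of $A_w$ containing $D$, then $C'$ and $C''$ are both elliptic in the nonseparating sphere with vertex group $C''*\langle y\rangle$.

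By Proposition~\ref{corank two}, we may choose representatives so that $C^f\subset A_{u^f}\cap A_{w^f}$. The quasi-isometries $f_{u,C}$ and $f_{w,C}$ are at bounded distance. So they send $D$ to the same conjugacy class of corank one factors of $C^f$. Let $D^*$ be a representative.

The groups $A_u$, $A_w$, $A_{u^f}$, and $A_{w^f}$ have rank at least $7$. So Proposition~\ref{corank two} also applies to $f_u$, to $f_w$, and to their quasi-inverses. Applied to $f_u$ and the factor $D$, it shows that $C'^f$ has a representative in $A_{u^f}$ containing $D^*$. This representative is not $C^f$, since $C'$ and $C$ are not conjugate.

Applied to a quasi-inverse of $f_w$, it shows that every corank one factor of $A_{w^f}$ containing $D^*$ is conjugate to $C''^f$ for some $C''\subset A_w$ containing $D$. Since $C'$ and $C''$ are elliptic in a nonseparating sphere $v$, both $C'^f$ and $C''^f$ are elliptic in $v^f$. Lemma~\ref{antipode} now shows that $u^f$ and $w^f$ are adjacent.

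The same argument applies to a quasi-inverse of $f$, so $v\mapsto v^f$ is a graph isomorphism. The largest cliques of $\Nc(F_n)$ have $3n-3$ vertices, as is seen from the sphere system dual to a $3$-edge-connected trivalent graph of rank $n$. Hence $n=n'$. By Theorem~\ref{HW}, the isomorphism is induced by an element $\varphi\in\Out(F_n)$. By Proposition~\ref{bijection}, the distance from $f$ to $\varphi$ is bounded in terms of $K$ and $n$.

Finally, suppose that $\varphi'\in\Out(F_n)$ is also at bounded distance from $f$. Then $\varphi'(v)=v^{\varphi'}=v^f=\varphi(v)$ for all $v\in\Nc$, and so $\varphi'=\varphi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} J. Aramayona and C. J. Leininger, \emph{Finite rigid sets in curve complexes}, J. Topol. Anal. \textbf{5} (2013), 183--203.

\bibitem{AS} J. Aramayona and J. Souto, \emph{Automorphisms of the graph of free splittings}, Michigan Math. J. \textbf{60} (2011), 483--493.

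\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky, and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. \textbf{16} (2012), 781--888.

\bibitem{BL} E. A. Bering IV and C. J. Leininger, \emph{Finite rigid sets in sphere complexes}, arXiv:2204.02204.

\bibitem{BB} M. Bestvina and M. R. Bridson, \emph{Rigidity of the free factor complex}, preprint, 2023.

\bibitem{BCH} M. Bestvina, J. Chaika, and S. Hensel, \emph{Connectivity of the Gromov boundary of the free factor complex}, arXiv:2105.01537.

\bibitem{BI} B. H. Bowditch and F. Iezzi, \emph{Projections of the sphere graph to the arc graph of a surface}, J. Topol. Anal. \textbf{10} (2018); arXiv:1512.04420.

\bibitem{BM} M. Brandenbursky and M. Marcinkowski, \emph{Aut-invariant norms and Aut-invariant quasimorphisms on free and surface groups}, Comment. Math. Helv. \textbf{94} (2019), 661--687.

\bibitem{FM} B. Farb and L. Mosher, \emph{The geometry of surface-by-free groups}, Geom. Funct. Anal. \textbf{12} (2002), 915--963.

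\bibitem{Ga} D. Gabai, \emph{On the topology of ending lamination space}, Geom. Topol. \textbf{18} (2014), 2683--2745.

\bibitem{GP} S. Gadgil and S. Pandit, \emph{Algebraic and geometric intersection numbers for free groups}, Topology Appl. \textbf{156} (2009), 1615--1619.

\bibitem{Ham} U. Hamenst\"adt, \emph{Spotted disk and sphere graphs I}, New York J. Math. \textbf{27} (2021), 881--902.

\bibitem{HH} U. Hamenst\"adt and S. Hensel, \emph{Submanifold projections and hyperbolicity in $\Out(F_n)$}, arXiv:2403.18698.

\bibitem{HM} M. Handel and L. Mosher, \emph{The free splitting complex of a free group, I: hyperbolicity}, Geom. Topol. \textbf{17} (2013), 1581--1672.

\bibitem{Ha} A. Hatcher, \emph{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. \textbf{70} (1995), 39--62.

\bibitem{HiH} A. Hilion and C. Horbez, \emph{The hyperbolicity of the sphere complex via surgery paths}, J. Reine Angew. Math. \textbf{730} (2017), 135--161.

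\bibitem{HW} C. Horbez and R. D. Wade, \emph{Commensurations of subgroups of $\Out(F_N)$}, Trans. Amer. Math. Soc. \textbf{373} (2020), 2699--2742.

\bibitem{HuW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

\bibitem{Iv} N. V. Ivanov, \emph{Automorphism of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no.~14, 651--666.

\bibitem{KK} M. Kapovich and B. Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. \textbf{69} (2005), 279--352.

\bibitem{Ph} W. Pho-On, \emph{Infinite unicorn paths and Gromov boundaries}, Groups Geom. Dyn. \textbf{11} (2017), 353--370.

\bibitem{RS} K. Rafi and S. Schleimer, \emph{Curve complexes are rigid}, Duke Math. J. \textbf{158} (2011), 225--246.

\bibitem{SS} L. Sabalka and D. Savchuk, \emph{Submanifold projection}, arXiv:1211.3111.

\bibitem{Sch} S. Schleimer, \emph{The end of the curve complex}, Groups Geom. Dyn. \textbf{5} (2011), 169--176.

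\bibitem{St} J. R. Stallings, \emph{Whitehead graphs on handlebodies}, Geometric group theory down under (Canberra, 1996), de Gruyter, 1999, 317--330.

\bibitem{Wr} A. Wright, \emph{Spheres in the curve graph and linear connectivity of the Gromov boundary}, preprint, 2023.

\end{thebibliography}

\end{document}
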